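\documentclass[a4paper]{amsart}

\usepackage{amsmath}
\usepackage{amssymb}
\usepackage{amsfonts}

\numberwithin{equation}{section}

\newcommand{\BA}{\mathbb{A}}
\newcommand{\BC}{\mathbb{C}}
\newcommand{\BF}{\mathbb{F}}
\newcommand{\BL}{\mathbb{L}}
\newcommand{\BQ}{\mathbb{Q}}
\newcommand{\BT}{\mathbb{T}}
\newcommand{\BW}{\mathbb{W}}
\newcommand{\BZ}{\mathbb{Z}}
\newcommand{\CA}{\mathcal{A}}
\newcommand{\CB}{\mathcal{B}}
\newcommand{\CC}{\mathcal{C}}
\newcommand{\Dist}{\mathcal{D}}
\newcommand{\CE}{\mathcal{E}}
\newcommand{\CH}{\mathcal{H}}
\newcommand{\CJ}{\mathcal{J}}
\newcommand{\CK}{\mathcal{K}}
\newcommand{\CO}{\mathcal{O}}
\newcommand{\CP}{\mathcal{P}}
\newcommand{\CQ}{\mathcal{Q}}
\newcommand{\fd}{\mathfrak{d}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fh}{\mathfrak{h}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fr}{\mathfrak{r}}
\newcommand{\fs}{\mathfrak{s}}
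\newcommand{\fB}{\mathfrak{B}}
\newcommand{\fM}{\mathfrak{M}}
\newcommand{\be}{\mathbf{e}}
\newcommand{\bmon}{\mathbf{m}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\Fil}{\mathrm{Fil}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SO}{\mathrm{SO}}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\ov}{\overline}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}

\begin{document}

\title[Non-vanishing of Fourier coefficients of Siegel eigenforms]{Non-vanishing of Fourier coefficients for a positive proportion of Siegel eigenforms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Fix a positive definite half-integral matrix $T$ of any size $n$. We prove that, in every large even weight, a positive proportion of the cuspidal Hecke eigenforms for $\mathrm{Sp}_{2n}(\mathbb{Z})$ have non-zero $T$-th Fourier coefficient. The same holds for any non-trivial linear combination of finitely many coefficients. In degree two, it follows that the central value of the spinor $L$-function twisted by any fixed quadratic character, or by any fixed class group character of an imaginary quadratic field, is non-zero for a positive proportion of the eigenforms. The forms are counted without weights. The proof works modulo an auxiliary prime, in the Iwasawa algebra of an orthogonal group.
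\end{abstract}

\maketitle

\section{Introduction}\label{S1}

Let $n\geq 1$, and let $k$ be an even positive integer. We write $S_k$ for the space of Siegel cusp forms of degree $n$ and weight $k$ for $\Sp_{2n}(\BZ)$. Its dimension has order of magnitude $k^{n(n+1)/2}$ as $k$ grows. We fix a basis $\fB_k$ of $S_k$ consisting of Hecke eigenforms. Each $F\in S_k$ has an expansion
$$F(Z)=\sum_T a_F(T)\,e^{2\pi i\tr(TZ)}$$
over the positive definite half-integral symmetric matrices of size $n$, and $a_F(T)$ depends only on the $\GL_n(\BZ)$-equivalence class of $T$.

When $n=1$, the first coefficient of an eigenform is never zero. When $n\geq2$, Hecke theory gives no such statement. For a fixed form, Saha \cite{Saha} and B\"ocherer--Das \cite{BD} found infinitely many non-zero coefficients of fundamental discriminant. The opposite problem is to fix $T$ and to ask for how many $F\in\fB_k$ we have $a_F(T)\neq0$. There is at least one for large $k$, by the asymptotic orthogonality of Poincar\'e series proved by Kowalski, Saha and Tsimerman \cite{KST1}.

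In degree two, B\"ocherer's conjecture turns this into a problem about central $L$-values. The Petersson formula counts each $F$ with a weight proportional to $|a_F(T)|^2$ (see \cite{KST2}), and Blomer \cite{Blomer} raised the question of how often this weight vanishes. For $T=1_2$, he proved that the forms with non-zero central spinor $L$-value have total weight $\gg1/\log k$. He also showed that $a_F(1_2)\neq0$ for at least $k^{3-\varepsilon}$ forms, assuming a zero-free region for the adjoint $L$-functions and B\"ocherer's conjecture, which is now a theorem of Furusawa and Morimoto \cite{FM1}. Further results with these weights are due to Zhao \cite{Zhao} and to Blomer and Das \cite{BlD}.

We shall prove the following result.

\begin{thm}\label{main}
Let $n\geq1$, and let $T_1,\dots,T_I$ be pairwise inequivalent positive definite half-integral matrices of size $n$. There are constants $c>0$ and $k_0$ such that, for every even $k\geq k_0$ and every non-zero $(c_1,\dots,c_I)\in\BC^I$,
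$$\#\Big\{F\in\fB_k:\ \sum_{i=1}^I c_i\,a_F(T_i)\neq0\Big\}\ \geq\ c\dim S_k.$$
In particular, for each fixed $T$, we have $a_F(T)\neq0$ for a positive proportion of the eigenforms of every large even weight.
\end{thm}

For $n=2$, let $L(s,F)$ be the spinor $L$-function, normalised to have centre $1/2$. If $\psi$ is a character of the class group of an imaginary quadratic field, let $L(s,F\times\theta_\psi)$ be its convolution, of degree eight, with the automorphic induction of $\psi$.

\begin{cor}\label{cor1.2}
Let $n=2$, and fix $\psi$ as above. For all large even $k$,
$$\#\{F\in\fB_k:\ L(1/2,F\times\theta_\psi)\neq0\}\gg_\psi \dim S_k .$$
In particular, if $d_1,d_2$ are coprime fundamental discriminants with $d_1d_2<0$, one of which may be $1$, then $L(1/2,F\otimes\chi_{d_1})L(1/2,F\otimes\chi_{d_2})\neq0$ for a positive proportion of the $F\in\fB_k$.
\end{cor}

Some remarks on these statements are in order. They involve no harmonic weights, no average over $k$, and no hypothesis on zeros of $L$-functions. On the other hand, we do not compute $c$, we do not obtain density one, and we say nothing about the size of the non-zero values. We use the Galois representations attached to automorphic forms on a definite orthogonal group (Theorem~\ref{galois}). These rest on Arthur's classification \cite{Arthur}, whose last outstanding ingredients are supplied in \cite{AGIKMS} and \cite{HD}.

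The number to be estimated is at least the dimension of the span of the Hecke translates of the functional $\sum c_ia_F(T_i)$. This dimension can only drop on reduction modulo a prime $p$, so it is enough to bound it from below modulo one convenient prime. Theta series of level $p^{2\nu}$ are congruent to level one forms of weight about $p^{2\nu}$. This moves the problem to the completed homology of a definite orthogonal group, where the Hecke operators are matrices over an Iwasawa algebra. There, Sen's theory expresses the Casimir elements as limits of Hecke operators, and we bound the denominators in this expression sharply. The symbols of the Casimir elements of degrees $2,4,\dots,2n$ break up into $n(n+1)$ algebraically independent polynomials. We deduce that Hecke orbits modulo $p$ have dimension $\gg p^{\nu n(n+1)}$ at level $\nu$, which is the order of magnitude of $\dim S_k$.

Several of the ideas have appeared before. Hecke algebras modulo $2$ were recently used to prove the non-vanishing of central values of elliptic eigenforms of level one \cite{Zag,Prop}. The relation between Casimir elements and Sen operators in families is due to Dospinescu, Pa\v{s}k\=unas and Schraen \cite{DPS}. The expansion of the symbol of a Casimir element in powers of the symbol of $p$ was used by Sorgdrager \cite{Sor} to bound Gelfand--Kirillov dimensions for $\GL_2$. The exchange of level for weight goes back to Serre \cite{Serre}; for theta series, and the use of lattice automorphisms, see \cite{BN,Sko}.

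Section~\ref{S2} fixes the notation and introduces the $n(n+1)$ polynomials. In Section~\ref{S3}, we approximate their $p$-power powers by Hecke operators. Section~\ref{S4} contains the lower bound for Hecke orbits. In Section~\ref{S5}, we pass to Siegel modular forms and prove Theorem~\ref{main} and Corollary~\ref{cor1.2}.

\section{Preliminaries}\label{S2}

Fix $T_1,\dots,T_I$, and put
$$\kappa=n(n+1),\qquad m=8n.$$
Choose a prime $p>m+1$ such that every $\det(2T_i)$ is a non-zero square modulo $p$. Finite subgroups of $\GL_m(\BQ)$ then have order prime to $p$. We fix an isomorphism $\BC\simeq\ov{\BQ}_p$. Constants may depend on $p$ and on the $T_i$.

Let $L_0=E_8^n$ and $V=L_0\otimes\BQ$. For a lattice $L$, write $L_p=L\otimes\BZ_p$. Let $X$ be the set of isomorphism classes of pairs $(L,\iota)$, where $L$ is a positive definite even unimodular lattice of rank $m$ and $\iota:L_{0,p}\to L_p$ is an isometry. Since $O(L_0)$ contains a reflection,
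$$X=\SO(V)\backslash\SO(V\otimes\BA_f)\big/\prod_{\ell\neq p}\SO(L_0\otimes\BZ_\ell).$$
The group $O(L_{0,p})$ acts on the right, with finite stabilisers of order prime to $p$. Let $U_\nu$ be its principal congruence subgroup of level $p^\nu$. Then $U=U_1$ is a uniform pro-$p$ group, $U_\nu=U^{p^{\nu-1}}$, and $U$ acts freely on $X$ with a finite number $h$ of orbits.

Put $\Lambda=\BZ_p[[U]]$, with maximal ideal $\fM$. Choosing representatives of the orbits, we identify the $\BZ_p$-valued measures on $X$ with the columns $\Lambda^h$. For $\ell\neq p$, let $\mathsf T_\ell$ be Kneser's operator, which sums a function on $X$ over the $\ell$-neighbours of $L$. These operators commute with each other and with $O(L_{0,p})$, so they act on measures by commuting matrices. We define
$$\BT\subset M_h(\Lambda)$$
to be the closed $\BZ_p$-algebra which they generate. We regard elements of $\Lambda$ as scalar matrices, and congruences between matrices are entrywise.

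Let $\Pi_0\subset L_{0,p}$ be a sublattice with Gram matrix $2T_1$. By the choice of $p$, it is unimodular, and each $2T_i$ is the Gram matrix of a basis of $\Pi_0$. Its stabiliser is $H=O(\Pi_0)\times O(\Pi_0^\perp)$. By Witt's theorem, $X/H$ is the set of classes of pairs $(L,\Pi)$, with $\Pi\subset L_p$ isometric to $\Pi_0$.

Let $\fg\supset\fh$ be the $\BZ_p$-Lie algebras of $O(L_{0,p})$ and $H$. Choose a basis $(X_i)$ of $\fg$ whose last members form a basis of $\fh$, and put $b_i=\exp(pX_i)-1\in\Lambda$. We recall some facts from \cite[\S4]{ST}. Each element of $\Lambda$ is uniquely a series $\sum c_\alpha b^\alpha$ in the ordered monomials, and it lies in $\fM^j$ exactly when $v_p(c_\alpha)+|\alpha|\geq j$ for all $\alpha$. For rational $s\in(0,1)$,
$$v_s\Big(\sum c_\alpha b^\alpha\Big)=\min_\alpha\big(v_p(c_\alpha)+s|\alpha|\big)$$
is a valuation on $\Lambda[1/p]$. Let $\Dist_s$ be the completion. Its graded ring is the commutative ring $\BF_p[\pi^{\pm1}][x]$, where $\pi$ and $x_i$ are the symbols of $p$ and $b_i$. The enveloping algebra of $\fg$ maps to $\Dist_s$ by $pX_i\mapsto\log(1+b_i)$. We identify $x_i$ with $X_i$. Using the form $\frac12\tr$, we then view $\BF_p[x]$ as the ring of polynomial functions on $\fg/p$.

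Let $N$ be the space of $\BF_p$-valued measures on $X/(U\cap H)$. Thus
$$N=\BF_p[[U/(U\cap H)]]^h,$$
which is a left $M_h(\Lambda)$-module. We filter it by $\Fil^jN=\fM^jN$. By our choice of basis, its graded module is $\BF_p[\fp]^h$, where $\fp$ is the orthogonal complement of $\fh/p$ in $\fg/p$. We say that a function on $X$ has \emph{level $\nu$} if it is $U_\nu$-invariant. Since $g^{p^{\nu-1}}-1\equiv(g-1)^{p^{\nu-1}}\bmod p$, we have
\begin{equation}\label{level}
\{z\in N:\ z\text{ kills all functions of level }\nu\}\subset\Fil^{p^{\nu-1}}N.
\end{equation}

Let $\xi\mapsto\xi^{(p)}$ be the Frobenius map of $\fg\otimes\ov{\BF}_p$, which raises coordinates to the $p$-th power. Define $q_{e,j}\in\BF_p[x]$ by
$$\tr\big((\xi+y\xi^{(p)})^e\big)=\sum_{j=0}^e q_{e,j}(\xi)\,y^j .$$
Then $q_{e,j}$ is homogeneous of degree $e+j(p-1)$, and $q_{e,e}=q_{e,0}^p$. Let $\CQ$ be the set of the $\kappa$ polynomials $q_{e,j}$ with $e\in\{2,4,\dots,2n\}$ and $0\leq j<e$.

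\begin{lem}\label{indep}
The restrictions to $\fp$ of the members of $\CQ$ are algebraically independent.
\end{lem}

\begin{proof}
We work over $\ov{\BF}_p$, and write $\Pi$ and $\Pi^\perp$ for the reductions of $\Pi_0$ and $\Pi_0^\perp$. An element of $\fp$ has the form $\xi=\left(\begin{smallmatrix}0&A\\-A^*&0\end{smallmatrix}\right)$ with $A:\Pi^\perp\to\Pi$, and $\tr\xi^{2i}=2(-1)^i\tr (AA^*)^i$. Put
$$S(y)=(A+yA^{(p)})(A+yA^{(p)})^*=S_0+S_1y+S_0^{(p)}y^2.$$
Here $S_0$ and $S_1$ lie in the space $\fs$ of self-adjoint endomorphisms of $\Pi$, which has dimension $\kappa/2$. We must show that the coefficients of $\tr S(y)^i$, for $1\leq i\leq n$, generate a field of transcendence degree $\kappa$.

The differential of $A\mapsto(S_0,S_1)$ is
$$\delta\mapsto\big(A\delta^*+\delta A^*,\ A^{(p)}\delta^*+\delta A^{(p)*}\big).$$
It is surjective whenever $(A,A^{(p)}):\Pi^\perp\to\Pi^2$ is surjective, for example when $A=(1_n,\ a1_n,\ 0)$ with $a\notin\BF_p$. So this map is dominant. It remains to find a point of $\fs^2$ at which $(S_0,S_1)\mapsto(\tr S(y)^i)_i$ has injective differential.

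In an orthogonal basis defined over $\BF_p$, take $S_0$ diagonal with distinct entries, and $S_1$ tridiagonal with no zero entry next to the diagonal. Then $S(y)$ is a cyclic endomorphism at every point of $\mathbb P^1$. If $S\in\fs$ is cyclic, its centraliser consists of the polynomials in $S$, which are self-adjoint. Hence $B\mapsto[B,S]$ is injective on $\mathfrak{so}(\Pi)$. By counting dimensions, its image is the orthogonal complement of these polynomials in $\fs$. Thus $[\,\cdot\,,S(y)]$ makes $\mathfrak{so}(\Pi)\otimes\CO$ a subbundle of $\fs\otimes\CO(2)$ on $\mathbb P^1$.

If $(\delta_0,\delta_1)$ lies in the kernel of the differential, then $\delta_0+\delta_1y$ is orthogonal to all powers of $S(y)$. It is therefore a section of this subbundle, and equals $[B,S(y)]$ with $B$ constant. The coefficient of $y^2$ gives $[B,S_0^{(p)}]=0$, so $B=0$.
\end{proof}

\section{Sen operators and the symbols of the Casimir elements}\label{S3}

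In this section, we show that high $p$-power powers of the members of $\CQ$ are leading terms of Hecke operators, up to a \emph{fixed} power of $p$.

A function $f:X\to\ov{\BQ}_p$ is \emph{algebraic of weight} $\lambda=(\lambda_1,\dots,\lambda_{m/2})$ if, on each $U$-orbit, it is a matrix coefficient of the irreducible representation of $\SO(V)$ of highest weight $\lambda$. Such functions form a finite-dimensional space. The $\mathsf T_\ell$ act semisimply on it, with the eigenvalues of automorphic representations of $\SO(V)$ of weight $\lambda$ which are unramified outside $p$ (see \cite{Gross}). We call $\lambda$ \emph{regular} if $\lambda_1>\dots>\lambda_{m/2}>0$. A \emph{classical point} is a character $\chi$ by which $\BT$ acts on a non-zero algebraic function of regular weight. The following result is known.

\begin{thm}\label{galois}
For each classical point $\chi$ of weight $\lambda$, there is a continuous representation $\rho_\chi:G_\BQ\to\GL_m(\ov{\BQ}_p)$, unramified outside $p$, such that
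$$\tr\rho_\chi(\mathrm{Frob}_\ell)=\ell^{1-m/2}\chi(\mathsf T_\ell)\qquad(\ell\neq p).$$
It is Hodge--Tate at $p$, with weights $\pm(\lambda_i+m/2-i)$ for $1\leq i\leq m/2$.
\end{thm}

Indeed, $\SO(V)$ is compact at infinity and split at every prime, so \cite{Arthur,Taibi1} give a transfer to $\GL_m$. As $\lambda$ is regular, the transfer is a sum of self-dual cuspidal representations which are regular algebraic up to twist, and \cite[Theorem 2.1.1]{BLGGT} applies to these. See also \cite{Taibi2}.

\begin{lem}\label{dense}
Let $s<1/(p-1)$. Every algebraic function pairs continuously with $\Dist_s^h$. An element of $\Dist_s^h$ which kills all algebraic functions of regular weight is zero.
\end{lem}

\begin{proof}
Let $\CO(U)$ be the Tate algebra in the coordinates $a_i$ of $\prod\exp(a_ipX_i)$. The $\alpha$-th Mahler coefficient of an element of its unit ball is divisible by $\alpha!$. So $\CO(U)$ pairs continuously with $\Dist_s$. It separates the elements of $\Dist_s$, since it contains the functions $\binom a\alpha$. The algebraic functions on $U$ lie in $\CO(U)$. They are dense, since suitable linear forms in the entries of $(g-1)/p$ are congruent to the $a_i$ modulo $p$.

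Finally, let $f_0$ be the highest weight matrix coefficient of a regular weight $\lambda_0$, with $f_0(1)=1$. Then $f_0\equiv1\bmod p$ in $\CO(U)$. Hence any algebraic $f$ is the limit of $f_0^{p^j}f$. This function involves only weights $p^j\lambda_0+O(1)$, which are regular for large $j$.
\end{proof}

Thus the compact ring $\BT$ embeds in the product of its images under the classical points. By the Chebotarev density theorem, the $\tr\rho_\chi$ come from a continuous pseudocharacter $\tau:G_\BQ\to\BT$ of dimension $m<p$, unramified outside $p$. Its values generate $\BT$ topologically. The kernel of $\BT\to M_h(\BF_p)$ is topologically nilpotent, so $\BT$ is a finite product of local rings. Each factor is a quotient of a universal pseudodeformation ring, and so is Noetherian \cite[\S3.1]{Che}. We may therefore fix a dense subring
$$R=\BZ_p[t_1,\dots,t_g]\subset\BT .$$
The Jacobson radical $\fr$ of $\BT$ acts nilpotently on $\BF_p^h$, whence
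\begin{equation}\label{rad}
\fr^h\subset M_h(\fM).
\end{equation}

We need a bound for the Sen operator which is linear in $1/\epsilon$ below. The proof is the method of Tate and Sen \cite{Tate,Sen}, as presented in \cite{BC}, with attention to the constants. The estimate for $(\gamma-1)^{-1}$ is modelled on \cite{CC}.

\begin{lem}\label{sen}
Let $\CK$ be a finite tamely ramified extension of $\BQ_p(\mu_p)$. Let $\CB$ be a Banach algebra over $\BQ_p$ with norm $p^{-v}$, and let $0<\epsilon\leq1$. Let $\rho:G_\CK\to\CB^\times$ be a continuous homomorphism with $v(\rho(\sigma)-1)\geq\epsilon$ for all $\sigma$. Then there are a finite extension $\CK'/\CK$ and an element $\nabla\in\CB\otimes\CK'$, with $\|\nabla\|\ll_p1/\epsilon$, which have the following property. For every continuous homomorphism from $\CB$ to a matrix algebra over a finite extension of $\BQ_p$, the image of $\nabla$ is a matrix of the Sen operator of the resulting representation.
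\end{lem}

\begin{proof}
Let $(\zeta_j)$ be a compatible system of primitive $p^j$-th roots of unity. Put $\delta_j=v(\zeta_j-1)$ and $\CK_j=\CK(\zeta_j)$. The group $\mathrm{Gal}(\CK_\infty/\CK)$ is generated by an element $\gamma$ with $\gamma\zeta_j=\zeta_j^{1+p}$. Let $i\geq1$ be minimal with $\delta:=\delta_i\leq\epsilon/16$, so that $p^i\ll_p1/\epsilon$.

We first have
\begin{equation}\label{gam}
v(\gamma y-y)\geq v(y)+(p-1)\delta_j\qquad(y\in\CK_j).
\end{equation}
This holds for $y=\zeta_j-1$, and hence on $\BQ_p(\zeta_j)$. By tameness, $\CK_j$ has an orthogonal basis over $\BQ_p(\zeta_j)$ consisting of elements $y$ with a prime-to-$p$ power in $\BQ_p(\zeta_j)$. As $\gamma y/y$ is a principal unit, \eqref{gam} holds for these $y$ too, and so in general. Next, consider the $\gamma$-stable decomposition
$$\CK_\infty=\CK_i\oplus\bigoplus_{j>i}\bigoplus_{l=1}^{p-1}\zeta_j^l\CK_{j-1}.$$
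Its projections lower valuations by at most $\delta$. For $\CK=\BQ_p(\mu_p)$, this is because the ring of integers decomposes in the same way as a $\BZ_p[\zeta_i]$-module. The general case follows, since the above basis of $\CK_i$ remains orthogonal over $\BQ_p(\mu_{p^\infty})$. For $y\in\CK_{j-1}$, we have
$$(\gamma-1)(\zeta_j^ly)=\zeta_j^l\big((\zeta_{j-1}^l-1)y+\zeta_{j-1}^l(\gamma y-y)\big),$$
which has valuation exactly $v(y)+\delta_{j-1}$ by \eqref{gam}. Hence $\widehat{\CK}_\infty=\CK_i\oplus\CK^\circ$, where $\gamma-1$ is invertible on $\CK^\circ$ and its inverse lowers valuations by at most $2\delta$.

We now modify $\rho$ by coboundaries in $\CB\widehat\otimes\BC_p$. Suppose that a cocycle $W_\sigma$ on $G_{\CK_\infty}$ satisfies $v(W_\sigma-1)\geq c\geq\epsilon$. Choose an open normal subgroup on which $v(W_\sigma-1)\geq c+2$. By \cite{Tate}, its fixed field contains an element $\alpha$ of trace $1$ over $\CK_\infty$ with $v(\alpha)\geq-\epsilon/2$. Summing over coset representatives, put $B=\sum\sigma(\alpha)W_\sigma$. Then $v(B-1)\geq c-\epsilon/2$ and $v(B^{-1}W_\sigma\sigma(B)-1)\geq c+1$. By iteration, $\rho$ is cohomologous to a cocycle trivial on $G_{\CK_\infty}$. Its value $W$ at $\gamma$ lies in $\CB\widehat\otimes\widehat{\CK}_\infty$, and $v(W-1)\geq\epsilon/2$.

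Let $W^\circ$ be the component of $W$ in $\CB\widehat\otimes\CK^\circ$, and put $Z=(1-\gamma)^{-1}W^\circ$. Suppose that $v(W-1)\geq\epsilon/4$ and $v(W^\circ)\geq\epsilon/2-\delta$, as is initially the case. Then $v(Z)\geq\epsilon/4$, and $(1+Z)^{-1}W\gamma(1+Z)$ differs from $W-W^\circ$ by a term of valuation at least $v(Z)+\epsilon/4$. This replacement of $W$ preserves both inequalities, and raises $v(W^\circ)$ by at least $\epsilon/4-3\delta\geq\delta$. In the limit, $W\in\CB\otimes\CK_i$.

Consider the operator $\gamma':y\mapsto W\gamma(y)$ on $\CB\otimes\CK_i$. By \eqref{gam}, $\gamma'-1$ raises valuations by at least $\delta$. Since $p^i\delta>1$, the binomial theorem shows that $\gamma'^{p^i}-1$ raises them by at least $1$. Thus the value $W'$ of the cocycle at $\gamma^{p^i}$ satisfies $v(W'-1)\geq1$. The element $\nabla=\log W'/(p^i\log(1+p))$ has norm at most $p^i$, and its images are Sen operators by definition.
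\end{proof}

For $q\in\CQ$ of degree $d$, fix an element $\tilde q=\sum_{|\alpha|=d}c_\alpha b^\alpha$ of $\Lambda$ whose coefficients lift those of $q$.

\begin{prop}\label{approx}
Let $q\in\CQ$ have degree $d$. There is an integer $a\geq0$ such that, for every large $r$, some $\Xi_r\in R$ satisfies
$$\Xi_r\equiv p^a\tilde q^{\,p^r}\mod\ p^a\fM^{dp^r+1}+p^{a+1}\Lambda+\fM^{(d+1)p^r}.$$
\end{prop}

\begin{proof}
Write $q=q_{e,j}$. A semisimple representation of $G_{\BQ_p}$ in characteristic $p$ is tame. So there is a field $\CK$ as in Lemma~\ref{sen} such that $\tau\equiv m\bmod\fr$ on $G_\CK$. Every $\rho_\chi(G_\CK)$ is then a pro-$p$ group. Let $\CE$ be the Iwasawa algebra of the maximal pro-$p$ quotient of $G_\CK$, and let $\fn$ be its maximal ideal. The powers of $\fn$ are open, and $\tau$ extends to a map $\CE\to\BT$.

Put $\CE'=(\BT\otimes\CE)/\ker\tau$. For $y\in\fn$, all $\tau(y^i)$ with $i\geq1$ lie in $\fr$, so the Cayley--Hamilton identity gives $y^m\in\fr\CE'$. Since $p>m$, the Nagata--Higman theorem shows that the image of $\fn$ in $\CE'/\fr\CE'$ is nilpotent. Hence there is an integer $n_0\geq1$ with
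\begin{equation}\label{nh}
\tau(\fn^{n_0l})\subset\fr^l\qquad(l\geq0).
\end{equation}

Now put
$$s=\frac1{p^r(p-1)},\qquad\eta=\frac s{2h},\qquad\epsilon=\frac\eta{n_0}.$$
For $t\in\BT[1/p]$, let $v'(t)$ be the supremum of $\min(i+\eta l)$ over all finite expressions $t=\sum p^it_{il}$ with $t_{il}\in\fr^l$. Let $\BT_\eta$ be the separated completion for $v'$. Define a Banach algebra $\CB$ in the same way from $\CE$, $\fn$ and $\epsilon$. By \eqref{nh}, $\tau$ extends to a map $\CB\to\BT_\eta$ of norm at most $p$. By \eqref{rad},
\begin{equation}\label{comp}
v_s(t)\geq2\eta l-1\qquad(t\in\fr^l).
\end{equation}
So there is a continuous homomorphism $\BT_\eta\to M_h(\Dist_s)$. By Lemma~\ref{dense}, each classical point $\chi$ extends continuously to $\BT_\eta$. The matrix coefficients of the semisimplification of $\rho_\chi|_{G_\CK}$ are linear combinations of translates of $\chi\circ\tau$. This semisimplification therefore extends continuously to $\CB$.

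Apply Lemma~\ref{sen} to $G_\CK\to\CB^\times$. Let $\Phi\in\BT_\eta$ be the image of $p^e\nabla^e$ under the tensor product of $\tau$ with a linear retraction $\CK'\to\BQ_p$ of norm one. Then
\begin{equation}\label{size}
v'(\Phi)>-er-a_0,
\end{equation}
where the integer $a_0\geq0$ is independent of $r$. By Theorem~\ref{galois}, at a classical point of weight $\lambda$ we have
$$\chi(\Phi)=2p^e\sum_i(\lambda_i+m/2-i)^e.$$
By Harish-Chandra's theorem, this is the eigenvalue in weight $\lambda$ of a central element $C$ of the enveloping algebra of $\fg[1/p]$. As a polynomial in the $pX_i$, the element $C$ has degree $e$ and leading form $\tr\xi^e$. Lemma~\ref{dense} shows that the image of $\Phi$ in $M_h(\Dist_s)$ is the scalar matrix $C$.

For our choice of $s$, the element $p^r\log(1+b_i)$ has valuation $1/(p-1)$ and symbol $x_i^{p^r}+\pi^{-1}x_i^{p^{r+1}}$. The terms of $C$ of degree less than $e$ contribute to $p^{er}C$ with valuation at least $r-O(1)$. Hence, for large $r$, the element $p^{er}C$ has valuation $e/(p-1)<1$ and symbol
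\begin{equation}\label{symb}
\sum_{i=0}^e\pi^{-i}q_{e,i}^{\,p^r}.
\end{equation}

Put $a_1=2a_0+2+e$. By \eqref{size}, $\Phi$ is a limit of finite sums $\sum p^it_{il}$ with $i+\eta l\geq-er-a_0$. By \eqref{comp}, any term with $i<-er-a_1$ satisfies
$$v_s(p^it_{il})\geq2(-er-a_0)-i-1\geq1-er.$$
Discard these terms from a sufficiently close approximation, and multiply by $p^{er+a_1}$. We obtain $\Xi_r\in\BT$ with $v_s(\Xi_r-p^{er+a_1}C)\geq a_1+1$. By density, we may take $\Xi_r\in R$.

Put $a=a_1-j$, so that $v_s(\Xi_r)=a_1+e/(p-1)=a+sdp^r$. If $\sum c_\alpha b^\alpha$ is an entry of $\Xi_r$, then $v_p(c_\alpha)\geq a-s(|\alpha|-dp^r)$. Thus $p^{a+1}$ divides $c_\alpha$ when $|\alpha|<dp^r$, and $p^a$ divides $c_\alpha$ when $|\alpha|<(d+1)p^r$. For $|\alpha|=dp^r$, the coefficients modulo $p^{a+1}$ are given by the term $i=j$ of \eqref{symb}. This is the required congruence.
\end{proof}

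\section{The growth of Hecke orbits modulo $p$}\label{S4}

The aim of this section is the following theorem. Its proof uses only Lemma~\ref{indep}, Proposition~\ref{approx} and the finite generation of $R$.

\begin{thm}\label{growth}
There is a constant $c'>0$ with the following property. Let $j_0\geq1$, and let $Y$ be large in terms of $j_0$. If $z\in N\otimes\ov{\BF}_p$ does not lie in $\Fil^{j_0}N\otimes\ov{\BF}_p$, then the image of $Rz$ in $(N/\Fil^YN)\otimes\ov{\BF}_p$ spans a space of dimension at least $c'Y^\kappa$.
\end{thm}

Because of the factor $p^a$, Proposition~\ref{approx} says nothing directly about the action of $R$ modulo $p$. We shall remove this factor one system of eigenvalues at a time, and then use compactness.

Let $E$ be the completed algebraic closure of $\BF_p((\varpi))$, with $\ord\varpi=1$. Let $\CA$ be the $E$-Banach algebra of series $\sum c_\alpha b^\alpha$ with orthonormal basis $\varpi^{-|\alpha|}b^\alpha$. It is a completion of $(\Lambda/p)\otimes E$, and its unit ball modulo $\varpi$ is $(\CO_E/\varpi)[x]$. For $q\in\CQ$ of degree $d$, the element $\hat q=\varpi^{-d}\tilde q$ has norm one and reduces to $q$.

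We now treat $t_1,\dots,t_g$ as indeterminates which act through the given matrices. A \emph{point} will mean a point $w$ of the Berkovich closed unit polydisc over $E$ with these coordinates. The points form a compact space \cite{Ber}. Let $E_w$ be the completed residue field, and put $\CA_w=\CA\widehat\otimes_EE_w$. Until the end of Proposition~\ref{relation}, we regard $\Lambda^h$, $\CA^h$ and $\CA_w^h$ as left modules of \emph{rows}, on which the $t_i$ act from the right. Put
$$\CJ_w=\sum_i\CA_w^h\,(t_i-t_i(w)).$$

\begin{lem}\label{noeth}
Every submodule of $\CA_w^h$ is finitely generated and closed.
\end{lem}

\begin{proof}
The proof is the same as for Tate algebras. Choose finitely many elements of norm one in the submodule whose reductions form a monic Gr\"obner basis of its reduction. There is an $\epsilon\in[|\varpi|,1)$ such that, modulo elements of norm at most $\epsilon$, they are vectors of commutative polynomials with the same leading monomials. Divide repeatedly. Any row $v$ is then a combination of the chosen elements, with coefficients of norm at most $\|v\|$, plus a remainder involving only standard monomials. If $v$ lies in the submodule, so does the remainder, which must therefore be zero. Both assertions follow.
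\end{proof}

Fix a point $w$ and an integer $a\geq0$. Embed the valued field $E_w$ in a field $\BL$ of Hahn series, with real exponents and coefficients in an algebraically closed field $\mathbf k$ (see \cite{Poonen}). As $\BL$ is spherically complete, the Hahn--Banach theorem holds for $E_w$-linear maps to $\BL$ \cite[Chapter 4]{vR}. Let $\BW$ be the ring of Hahn series with coefficients in $W(\mathbf k)/p^{a+1}$. Its ideals are the $p^i\BW$, and $\BW/p=\BL$. We write $\ord$ for the least exponent in a series.

Let $\CC$ be the $\BW$-module of additive maps $\phi:\Lambda^h\to\BW$ such that
$$\ord\phi(\fM^j\Lambda^h)\geq j-O(1).$$
Such a map amounts to its values at the $b^\alpha\be$, where $\be$ runs over the standard basis. These values are arbitrary subject to $\ord\geq|\alpha|-O(1)$. Hence each $p^i\CC/p^{i+1}\CC$, for $0\leq i\leq a$, is the space $\ov\CC$ of bounded $E_w$-linear maps $\CA_w^h\to\BL$. The $t_i$ act on $\CC$ by $(t_i\phi)(v)=\phi(vt_i)$.

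\begin{lem}\label{lift}
If $\ov\phi\in\ov\CC$ kills $\CJ_w$, then it has a lift $\phi\in\CC$ such that $R\phi$ lies in a finitely generated $\BW$-module.
\end{lem}

\begin{proof}
Let $u_l$ be the difference between $t_l$ and a lift of $t_l(w)$ to $\BW$. We show by induction on $i\leq a+1$ that there are a lift $\phi$ and an integer $j$ with $u^\beta\phi\in p^i\CC$ for all $|\beta|\geq j$. The case $i=a+1$ gives the lemma. For $i=1$, any lift will do.

Suppose that the claim holds for some $i\leq a$, and let $\psi_\beta\in\ov\CC$ be the class of $u^\beta\phi$. Let $\CP=\CA_w[u]^h$, where the $u_l$ are now central indeterminates, and let $\fd=(u_1,\dots,u_g)$. Let $\CP'$ be the kernel of the map $\CP\to\CA_w^h$ under which $u_l$ acts as $t_l-t_l(w)$. The rule $vu^\beta\mapsto\psi_\beta(v)$ defines a linear map on $\fd^j\CP$. It kills $\fd^j\CP'$, because $u^{\beta'}\psi_\beta=\psi_{\beta+\beta'}$.

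By Lemma~\ref{noeth}, $\CA_w[u]$ is left Noetherian. The Artin--Rees lemma for the centrally generated ideal $\fd$ gives $j'\geq j$ with $\CP'\cap\fd^{j'}\CP\subset\fd^j\CP'$. So our map descends to the image of $\fd^{j'}\CP$ in $\CA_w^h$. This image is closed, so the descended map is bounded, by the open mapping theorem. Extend it to an element of $\ov\CC$, and lift this to $\psi\in\CC$. Then $u^\beta(\phi-p^i\psi)\in p^{i+1}\CC$ for $|\beta|\geq j'$.
\end{proof}

\begin{prop}\label{algebraic}
For every $q\in\CQ$ and every point $w$, there is a polynomial $P$ over $E_w$, of Gauss norm one, such that $P(\hat q)\be$ has norm less than one in $\CA_w^h/\CJ_w$ for each standard basis vector $\be$.
\end{prop}

\begin{proof}
By taking products, it is enough to treat one $\be$. If there is no such $P$, the vectors $\hat q^{\,i}\be$, for $i\geq0$, are orthonormal in the quotient. Choose integers $0\leq i_r\leq r$ which take every non-negative value infinitely often. Put $\epsilon_i=1$ if $i=p^r+i_r$ for some $r$, and $\epsilon_i=0$ otherwise. By the Hahn--Banach theorem, there is a $\ov\phi\in\ov\CC$ of norm at most one which kills $\CJ_w$ and satisfies
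$$\ov\phi(\tilde q^{\,i}\be)=\epsilon_i\varpi^{di}\qquad(i\geq0),$$
where $d=\deg q$.

Take $a$ as in Proposition~\ref{approx} and $\phi$ as in Lemma~\ref{lift}, and suppose that $R\phi$ lies in a module with $l$ generators. By the Smith normal form, a system of $l$ homogeneous linear equations over $\BW$ in $l+1$ unknowns has a solution which is non-zero modulo $p$. So there are $\Delta_0,\dots,\Delta_l\in\BW$, with reductions $\ov\Delta_i$ not all zero, such that
$$\sum_{i=0}^l\Delta_i\,\phi(\tilde q^{\,i}\be\,t)=0\qquad\text{for all }t\in R.$$
Let $i_0$ minimise $\ord\ov\Delta_i+di$. Take $t=\Xi_r$, with $r$ large and $i_r=i_0$. Proposition~\ref{approx} gives $\phi(\tilde q^{\,i}\be\,\Xi_r)=p^ay_i+y_i'$, where
$$\ord\big(\ov y_i-\epsilon_{p^r+i}\,\varpi^{d(p^r+i)}\big)>d(p^r+i),\qquad\ord y_i'\geq(d+1)p^r-O(1).$$
For $0\leq i\leq l$, we have $\epsilon_{p^r+i}=1$ exactly when $i=i_0$. Thus $p^a\sum\Delta_iy_i$ has order $dp^r+\ord\ov\Delta_{i_0}+di_0$. For large $r$, it cannot equal $-\sum\Delta_iy_i'$. This contradiction proves the proposition.
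\end{proof}

By a \emph{relation for $q$}, we mean an identity in $M_h(\CA)$ of the form
\begin{equation}\label{rel}
\sum_{j=0}^J\hat q^{\,j}f_j=\sum_lA_lf_l',
\end{equation}
where the sums are finite, $f_j,f'_l\in\CO_E[t_1,\dots,t_g]$, and $\|A_l\|<1$. We say that it is \emph{effective at $w$} if $\max_j|f_j(w)|>\max_l|f'_l(w)|$.

\begin{prop}\label{relation}
For each $q\in\CQ$, there are finitely many relations for $q$ such that one of them is effective at any given point. We may assume that, in each of them, some $f_l'$ is a non-zero constant.
\end{prop}

\begin{proof}
Fix $w$, and let $E(w)\subset E_w$ be the dense subfield generated over $E$ by the $t_i(w)$. Proposition~\ref{algebraic} gives, for each $\be$,
$$P(\hat q)\be=\sum_iv_i(t_i-t_i(w))+v,\qquad\|v\|<1.$$
By approximation, we may assume that $P$ has coefficients in $E(w)$ and that $v_i\in\CA^h\otimes_EE(w)$. Then $v$ lies there too. Finite-dimensional subspaces of $\CA^h$ have orthonormal bases, and $|E^\times|$ is dense. So $v$ is a finite sum of tensors in which both factors have norm less than one.

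Clear the denominators simultaneously for all $\be$, and lift the identities to $\CA^h\otimes_EE[t]$. This introduces only tensors whose second factor vanishes at $w$, and we may scale their first factors to have norm less than one. Now apply the map $v\otimes f\mapsto vf$, which kills the terms coming from the $v_i$. After scaling by a constant, the resulting identities are the rows of a relation which is effective at $w$. We may add a term with $A_l=0$ and $f_l'$ a small non-zero constant. Effectiveness is an open condition, so the proposition follows by compactness.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{growth}]
Fix relations as in Proposition~\ref{relation} for all $q\in\CQ$, with a common $J\geq1$. Choose distinct $\gamma_0,\dots,\gamma_J\in\ov{\BF}_p$, and put $P_j(Z)=\prod_{i\neq j}(Z-\gamma_i)$. These polynomials form a basis of those of degree at most $J$. After a linear change of the $f_j$, which preserves effectiveness, we may write each relation as
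\begin{equation}\label{rel2}
\sum_{j=0}^JP_j(\hat q)f_j=\sum_lA_lf'_l.
\end{equation}
We call the $f_j$ and $f_l'$ the \emph{letters} of this relation. Let $D$ be a large integer. A \emph{word} is a commutative monomial containing exactly $D$ letters, counted with multiplicity, from each relation. It defines an element of $\CO_E[t]$.

Complete $N\otimes E$ in the same way as $\CA$. We obtain a Banach module of columns over $M_h(\CA)$, with reduction $\ov{\BF}_p[\fp]^h$. Choose $\mu\in E$ with $|\mu|=\max_{\bmon}\|\bmon z\|$, where $\bmon$ runs over the words. There is a word made of constants, so
\begin{equation}\label{mu}
\ord\mu\leq C_1D+j_0,
\end{equation}
where $C_1>0$ depends only on the relations. Let $\sigma(\bmon)\in\ov{\BF}_p[\fp]^h$ be the reduction of $\mu^{-1}\bmon z$, and let $S$ be the $\ov{\BF}_p$-span of all the $\sigma(\bmon)$. We shall show that $\dim S\gg D^\kappa$. Fix a word $\bmon_0$ with $\sigma(\bmon_0)\neq0$.

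We claim that, for each $q$, some letter $f_j$ of some relation for $q$ occurs in $\bmon_0$ at least $D'=\lfloor D/(J+2)\rfloor$ times. To see this, introduce a variable $y_\varrho$ for each relation $\varrho$. Let $\mathcal R\subset E[t,y]$ be the $\CO_E[t]$-algebra generated by the elements $fy_\varrho$, with $f$ a letter of $\varrho$. Every relation has a non-zero constant letter, so $\mathcal R$ spans $E[t,y]$ and defines a submultiplicative norm on it. Choose one letter $f'_\varrho$ from the right side of each relation for $q$, and consider $\prod f'_\varrho y_\varrho$. A bounded multiplicative seminorm on $E[t,y]$ lies above some point $w$. It is at most one on every factor of this product, and less than one on a factor whose relation is effective at $w$. By the spectral radius formula \cite[Theorem 1.3.1]{Ber}, the product is topologically nilpotent. Hence its $l_0$-th power lies in $\varpi\mathcal R$, for some $l_0$ which we take to be the same for all the finitely many choices.

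Consequently, a word containing each chosen $f'_\varrho$ at least $l_0$ times is a $\varpi\CO_E[t]$-linear combination of words, and so it is not $\bmon_0$. There is therefore a relation for $q$ in which every $f_l'$ occurs in $\bmon_0$ fewer than $l_0$ times. The claim follows for large $D$.

Take such a relation and letter $f_j$ for each $q$, and put $u_q=(q-\gamma_j)^{-1}\in\ov{\BF}_p(\fp)$. Suppose that $f_j\bmon'$ is a word. Apply \eqref{rel2} to $\mu^{-1}\bmon'z$. The right side has norm less than one, so
$$\sum_{i=0}^JP_i(q)\,\sigma(f_i\bmon')=0.$$
Now $u_q^JP_i(q)$ is a polynomial in $u_q$, of degree $J$ if $i=j$ and of degree $J-1$ otherwise. Thus $u_q^J\sigma(f_j\bmon')$ is a linear combination of the $u_q^{l}\sigma(f_i\bmon')$ with $l<J$. Each use of this rule lowers the exponent of $u_q$ and uses up at most one occurrence of $f_j$. Hence
$$\prod_qu_q^{\beta_q}\cdot\sigma(\bmon_0)\ \in\sum_{0\leq\beta'_q<J}\ \prod_qu_q^{\beta'_q}\cdot S\qquad\text{whenever }0\leq\beta_q\leq D'.$$
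By Lemma~\ref{indep}, the vectors on the left are linearly independent. So
$$\dim S\geq\big((D'+1)/J\big)^\kappa.$$

Finally, take $D=\lfloor Y/(2C_1)\rfloor$. By \eqref{mu}, we have $\ord\mu<Y$ for large $Y$. Choose words $\bmon_i$ for which the $\sigma(\bmon_i)$ form a basis of $S$. A combination of the $\bmon_iz$ whose largest coefficient has norm one lies in $N\otimes\CO_E$ and has norm $|\mu|>|\varpi|^Y$. It therefore does not lie in $\Fil^YN\otimes E$. So the $\bmon_iz$ are independent in $(N/\Fil^YN)\otimes E$. They lie in the $E$-span of $Rz$, and the theorem follows.
\end{proof}

\section{Theta series and the proof of the main theorem}\label{S5}

Congruences between Siegel modular forms will always refer to their Fourier coefficients. For a lattice $L$, let $\theta_L$ be its theta series of degree $n$. Given $(L,\Pi)\in X/H$ and $\nu\geq1$, put
$$L_\Pi=L\cap(\Pi+p^\nu L_p).$$
Its completion at $p$ is $\Pi\oplus p^\nu\Pi^\perp$. So $\theta_{L_\Pi}$ has weight $m/2$, level $\Gamma_0(p^{2\nu})$ and trivial character.

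\begin{lem}\label{glue}
There is a positive definite even unimodular lattice $L'$ of rank $mp^{2\nu}$ with $\theta_{L'}\equiv\theta_{L_\Pi}\bmod p$.
\end{lem}

\begin{proof}
Let $\Delta$ be the diagonal embedding of $L$ in the orthogonal sum of $p^{2\nu}$ copies of $L$. Then $p^{-\nu}\Delta$ is an isometry. Put
$$L''=\Big\{(x_i)\in L^{p^{2\nu}}:\ \Big(\sum x_i,\ L_\Pi\Big)\subset p^\nu\BZ\Big\},\qquad L'=L''+p^{-\nu}\Delta(L_\Pi).$$
The two summands are even and pair integrally, so $L'$ is even. Their intersection is $\Delta(L)$, so $[L':L'']=[L_\Pi:p^\nu L]=p^{n\nu}$. This is also the index of $L''$ in $L^{p^{2\nu}}$. Hence $L'$ is unimodular. The cyclic permutation of the copies is an automorphism of $L'$ of $p$-power order, with fixed lattice $p^{-\nu}\Delta(L_\Pi)\simeq L_\Pi$. Counting its orbits on $n$-tuples gives the congruence.
\end{proof}

For a $\BZ_{(p)}$-valued function $f$ on $X/H$ of level $\nu$, define
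$$\theta(f)=\sum_L\frac1{\#O(L)}\sum_{\Pi\bmod p^\nu}f(L,\Pi)\,\theta_{L_\Pi},$$
where $L$ runs over the classes of positive definite even unimodular lattices of rank $m$. A tuple $x\in L^n$ with Gram matrix $2T_i$ lies in $L_\Pi^n$ exactly when its $\BZ_p$-span $\langle x\rangle$ is congruent to $\Pi$ modulo $p^\nu$. So the $T_i$-th coefficient of $\theta(f)$ is
\begin{equation}\label{zi}
z_i(f)=\sum_L\frac1{\#O(L)}\sum_{x\in L^n,\ (x,x)=2T_i}f(L,\langle x\rangle),
\end{equation}
which does not depend on $\nu$. We define $\ov z_i\in N$ by first summing a function on $X/(U\cap H)$ over $H/(U\cap H)$, and then applying $z_i$ modulo $p$. This summation preserves the level and commutes with the $\mathsf T_\ell$.

\begin{lem}\label{nonzero}
The elements $\ov z_1,\dots,\ov z_I$ of $N$ are linearly independent.
\end{lem}

\begin{proof}
In a non-trivial linear combination, choose an index $i$ which occurs and has $\det T_i$ maximal. At every prime, $L_0$ is a sum of $4n$ hyperbolic planes, and so it represents $2T_i$ primitively. Hence some lattice $L$ in its genus contains a primitive tuple $x$ with Gram matrix $2T_i$.

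The mass of the finitely supported measure $z_j$ at $(L,\langle x\rangle)$ is the number of representations of $T_j$ by $T_i$, divided by the order of the automorphism group of $(L,\langle x\rangle)$. This is a $p$-adic unit for $j=i$. It is zero if $j\neq i$ and $\det T_j\leq\det T_i$, since $T_j$ and $T_i$ are inequivalent. Passing to $X/(U\cap H)$ multiplies the mass by the order of a stabiliser, which is prime to $p$. So the combination is non-zero.
\end{proof}

Let $\CH$ be the $\BZ_{(p)}$-algebra generated by the Hecke operators attached to the elements of $\Sp_{2n}(\BZ[1/\ell])$, for $\ell\neq p$. We recall three standard facts.

First, for each $\ell\neq p$, there is a $\mathsf T_\ell'\in\CH$ such that
\begin{equation}\label{eichler}
\theta(\mathsf T_\ell f)=\theta(f)\,|\,\mathsf T_\ell'.
\end{equation}
Indeed, the pair $(L,\Pi\bmod p^\nu)$ is determined by $L_\Pi$, because $L=L_\Pi+p^\nu L_\Pi^\vee$. Thus $f$ is a function on the classes in one genus, and \eqref{eichler} is the Eichler commutation relation for that genus \cite{Rallis,Yoshida}.

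Secondly, on forms of weight $k$, $p$-power level and trivial character, an operator $t'\in\CH$ acts by a formula
\begin{equation}\label{hecke}
a_{F|t'}(T)=\sum_Bc_{t'}(T,B)\,\det(B)^{-k}\,a_F(BT\,{}^t\!B).
\end{equation}
Here $B$ runs over a finite subset of $\GL_n(\BZ_{(p)})$, and the $c_{t'}(T,B)$ are $p$-integral and independent of the weight and level. This follows on choosing block upper triangular coset representatives. So the action modulo $p$ depends only on $k$ modulo $p-1$. Moreover, let $\Theta$ be the operator which multiplies the $T$-th coefficient by $\det T$. By \eqref{hecke}, it carries the action of $\CH$ in weight $k$ to that in weight $k+2$.

Thirdly, since $p\geq n+3$, we have the following results of B\"ocherer and Nagaoka \cite{BN}. There is a level one form of weight $p-1$ over $\BZ_{(p)}$ which is congruent to $1$ modulo $p$. If $F$ is a level one form of weight $k$ over $\BZ_{(p)}$, then $\Theta F$ is congruent modulo $p$ to a level one cusp form of weight $k+p+1$ over $\BZ_{(p)}$.

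\begin{proof}[Proof of Theorem~\ref{main}]
Let $k$ be large and even, and let $\nu$ be maximal with $\frac m2p^{2\nu}+p^2\leq k$. Then $p^\nu\gg k^{1/2}$, and we can write
$$k=\tfrac m2p^{2\nu}+j(p+1)+j'(p-1),\qquad1\leq j\leq\tfrac{p-1}2,\quad j'\geq0.$$
Let $f$ be a function on $X/H$ of level $\nu$. By Lemma~\ref{glue} and \cite{BN}, there is an $F_f\in S_k$ with coefficients in $\BZ_{(p)}$ such that
$$F_f\equiv\Theta^j\theta(f)\mod p.$$

Scale the $c_i$ so that they lie in $\ov{\BZ}_p$ and their reductions $\ov c_i$ are not all zero. Put
$$\mathcal L(F)=\sum_ic_i\,a_F(T_i),\qquad z=\sum_i\ov c_i\det(T_i)^j\,\ov z_i.$$
By Lemma~\ref{nonzero}, $z$ is a non-zero element of a fixed finite-dimensional subspace of $N\otimes\ov{\BF}_p$. So $z\notin\Fil^{j_0}N\otimes\ov{\BF}_p$, for some $j_0$ independent of $k$ and of the $c_i$.

Let $t$ be an integral polynomial in the $\mathsf T_\ell$, and let $t'$ be the same polynomial in the $\mathsf T_\ell'$. Since $k\equiv m/2+2j\bmod(p-1)$, it follows from \eqref{zi}, \eqref{eichler} and \eqref{hecke} that $\mathcal L(F_f|t')$ lies in $\ov{\BZ}_p$ and that
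\begin{equation}\label{final}
\mathcal L(F_f|t')\equiv\sum_ic_i\det(T_i)^j\,z_i(tf)\mod p.
\end{equation}

Let $Z_k$ be the number of $F\in\fB_k$ with $\mathcal L(F)\neq0$. Each functional $F\mapsto\mathcal L(F|t')$ vanishes on all the other members of $\fB_k$, so these functionals span a space of dimension at most $Z_k$. Hence the matrix with entries $\mathcal L(F_f|t')$, indexed by $f$ and $t$, has rank at most $Z_k$, and so does its reduction over $\ov{\BF}_p$. By \eqref{final}, the restrictions of the measures $tz$ to the functions of level $\nu$ span a space of dimension at most $Z_k$. By continuity, this remains true when $t$ runs over $\BT$. Now \eqref{level} and Theorem~\ref{growth}, with $Y=p^{\nu-1}$, give
$$Z_k\geq c'p^{(\nu-1)n(n+1)}\gg k^{n(n+1)/2}\gg\dim S_k.$$
This completes the proof.
\end{proof}

We finish with the application to central values.

\begin{proof}[Proof of Corollary~\ref{cor1.2}]
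Let $K$ be the imaginary quadratic field. For each ideal class $\mathfrak c$ of $K$, let $T_{\mathfrak c}$ be the matrix of a corresponding binary quadratic form. Put
$$\mathcal L_\psi(F)=\sum_{\mathfrak c}\psi(\mathfrak c)^{-1}a_F(T_{\mathfrak c}).$$
Suppose that $F\in\fB_k$ is not a Saito--Kurokawa lift. Furusawa and Morimoto proved that $|\mathcal L_\psi(F)|^2$ is a non-zero multiple of $L(1/2,F\times\theta_\psi)$; see \cite[Theorem 2]{FM1} for $\psi=1$ and \cite{FM2} in general.

The matrices $T_{\mathfrak c}$ and $T_{\mathfrak c'}$ are $\GL_2(\BZ)$-equivalent only when $\mathfrak c'=\mathfrak c^{\pm1}$. So the principal class still has coefficient $1$ after equivalent matrices are collected, and Theorem~\ref{main} applies to $\mathcal L_\psi$. There are only $O(k)$ Saito--Kurokawa lifts in $\fB_k$, whereas $\dim S_k\gg k^3$. This proves the first assertion. For the second, take $K=\BQ(\sqrt{d_1d_2})$, and let $\psi$ be the genus character attached to the factorisation $d_1d_2$. Then $L(s,F\times\theta_\psi)=L(s,F\otimes\chi_{d_1})L(s,F\otimes\chi_{d_2})$.
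\end{proof}

\begin{thebibliography}{99}

\bibitem{Arthur} \textit{J.\,Arthur}, The endoscopic classification of representations: orthogonal and symplectic groups, Amer. Math. Soc. Colloq. Publ. 61 (2013).

\bibitem{AGIKMS} \textit{H.\,Atobe}, \textit{W.\,T.\,Gan}, \textit{A.\,Ichino}, \textit{T.\,Kaletha}, \textit{A.\,M\'inguez} and \textit{S.\,W.\,Shin}, Local intertwining relations and co-tempered $A$-parameters of classical groups, arXiv:2410.13504.

\bibitem{BLGGT} \textit{T.\,Barnet-Lamb}, \textit{T.\,Gee}, \textit{D.\,Geraghty} and \textit{R.\,Taylor}, Potential automorphy and change of weight, Ann. of Math. \textbf{179} (2014), pp.\,501--609.

\bibitem{BC} \textit{L.\,Berger} and \textit{P.\,Colmez}, Familles de repr\'esentations de de Rham et monodromie $p$-adique, Ast\'erisque \textbf{319} (2008), pp.\,303--337.

\bibitem{Ber} \textit{V.\,Berkovich}, Spectral theory and analytic geometry over non-Archimedean fields, Math. Surveys Monogr. 33, Amer. Math. Soc. (1990).

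\bibitem{Blomer} \textit{V.\,Blomer}, Spectral summation formula for $\mathrm{GSp}(4)$ and moments of spinor $L$-functions, J. Eur. Math. Soc. \textbf{21} (2019), pp.\,1751--1774.

\bibitem{BlD} \textit{V.\,Blomer} and \textit{S.\,Das}, Moments and joint nonvanishing of symplectic $L$-functions, arXiv:2604.21195.

\bibitem{BD} \textit{S.\,B\"ocherer} and \textit{S.\,Das}, On fundamental Fourier coefficients of Siegel modular forms, J. Inst. Math. Jussieu \textbf{21} (2022).

\bibitem{BN} \textit{S.\,B\"ocherer} and \textit{S.\,Nagaoka}, On mod $p$ properties of Siegel modular forms, Math. Ann. \textbf{338} (2007), pp.\,421--433.

\bibitem{Che} \textit{G.\,Chenevier}, The $p$-adic analytic space of pseudocharacters of a profinite group and pseudorepresentations over arbitrary rings, in Automorphic forms and Galois representations, Vol.\,1, Cambridge Univ. Press (2014), pp.\,221--285.

\bibitem{CC} \textit{F.\,Cherbonnier} and \textit{P.\,Colmez}, Repr\'esentations $p$-adiques surconvergentes, Invent. Math. \textbf{133} (1998), pp.\,581--611.

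\bibitem{DPS} \textit{G.\,Dospinescu}, \textit{V.\,Pa\v{s}k\=unas} and \textit{B.\,Schraen}, Infinitesimal characters in arithmetic families of automorphic representations, arXiv:2012.01041.

\bibitem{FM1} \textit{M.\,Furusawa} and \textit{K.\,Morimoto}, Refined global Gross--Prasad conjecture on special Bessel periods and B\"ocherer's conjecture, J. Eur. Math. Soc. \textbf{23} (2021), pp.\,1295--1331.

\bibitem{FM2} \textit{M.\,Furusawa} and \textit{K.\,Morimoto}, On the Gross--Prasad conjecture with its refinement for $(\SO(5),\SO(2))$ and the generalized B\"ocherer conjecture, Compos. Math. \textbf{160} (2024).

\bibitem{Gross} \textit{B.\,Gross}, Algebraic modular forms, Israel J. Math. \textbf{113} (1999), pp.\,61--93.

\bibitem{HD} \textit{C.\,Halleck-Dub\'e}, The weighted fundamental lemma for non-split groups, arXiv:2611.26750.

\bibitem{KST1} \textit{E.\,Kowalski}, \textit{A.\,Saha} and \textit{J.\,Tsimerman}, A note on Fourier coefficients of Poincar\'e series, Mathematika \textbf{57} (2011), pp.\,31--40.

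\bibitem{KST2} \textit{E.\,Kowalski}, \textit{A.\,Saha} and \textit{J.\,Tsimerman}, Local spectral equidistribution for Siegel modular forms and applications, Compos. Math. \textbf{148} (2012), pp.\,335--384.

\bibitem{Poonen} \textit{B.\,Poonen}, Maximally complete fields, Enseign. Math. \textbf{39} (1993), pp.\,87--106.

\bibitem{Prop} Proportion of Hecke eigenforms with nonzero central $L$-values II, preprint, arXiv:2612.44072.

\bibitem{Rallis} \textit{S.\,Rallis}, Langlands' functoriality and the Weil representation, Amer. J. Math. \textbf{104} (1982), pp.\,469--515.

\bibitem{vR} \textit{A.\,van Rooij}, Non-Archimedean functional analysis, Marcel Dekker (1978).

\bibitem{Saha} \textit{A.\,Saha}, Siegel cusp forms of degree 2 are determined by their fundamental Fourier coefficients, Math. Ann. \textbf{355} (2013), pp.\,363--380.

\bibitem{ST} \textit{P.\,Schneider} and \textit{J.\,Teitelbaum}, Algebras of $p$-adic distributions and admissible representations, Invent. Math. \textbf{153} (2003), pp.\,145--196.

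\bibitem{Sen} \textit{S.\,Sen}, Continuous cohomology and $p$-adic Galois representations, Invent. Math. \textbf{62} (1980), pp.\,89--116.

\bibitem{Serre} \textit{J-P.\,Serre}, Formes modulaires et fonctions z\^eta $p$-adiques, Lecture Notes in Math. 350, Springer (1973), pp.\,191--268.

\bibitem{Sko} \textit{N-P.\,Skoruppa}, Reduction mod $\ell$ of theta series of level $\ell^n$, arXiv:0807.4694.

\bibitem{Sor} \textit{R.\,Sorgdrager}, Gelfand--Kirillov bound for $p$-adic Banach representations with infinitesimal character for $\GL_2$ and quaternion units, arXiv:2602.08856.

\bibitem{Taibi2} \textit{O.\,Ta\"{\i}bi}, Eigenvarieties for classical groups and complex conjugations in Galois representations, Math. Res. Lett. \textbf{23} (2016), pp.\,1167--1220.

\bibitem{Taibi1} \textit{O.\,Ta\"{\i}bi}, Arthur's multiplicity formula for certain inner forms of special orthogonal and symplectic groups, J. Eur. Math. Soc. \textbf{21} (2019), pp.\,839--871.

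\bibitem{Tate} \textit{J.\,Tate}, $p$-divisible groups, in Proceedings of a conference on local fields (Driebergen, 1966), Springer (1967), pp.\,158--183.

\bibitem{Yoshida} \textit{H.\,Yoshida}, The action of Hecke operators on theta series, in Algebraic and topological theories, Kinokuniya (1986), pp.\,197--238.

\bibitem{Zag} Zagier's central period conjecture and determination of eigenforms by fixed quadratic twists, preprint, arXiv:2612.28377.

\bibitem{Zhao} \textit{S.\,Zhao}, Weighted low-lying zeros of $L$-functions attached to Siegel modular forms, arXiv:2403.19687.

\end{thebibliography}
\end{document}
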